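\documentclass{amsart}
\usepackage{amssymb,mathtools,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\Hil}{\mathscr{H}}
\newcommand{\Kil}{\mathscr{K}}
\newcommand{\Cone}{\mathscr{C}}
\newcommand{\Lip}{\mathsf{L}}
\newcommand{\ISO}{\mathsf{ISO}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
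\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Mostow rigidity for quantum metric spaces]{Mostow rigidity for the quantum metric spaces of closed hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ and $\Lambda$ be fundamental groups of closed hyperbolic $3$-manifolds. We prove that an embedding of group von Neumann algebras $L(\Gamma)\to L(\Lambda)$ whose Fourier coefficients have a finite first moment comes from a finite covering, up to a character and a unitary conjugation. Embeddings of this kind into matrix algebras over $L(\Lambda)$ exist exactly when the manifolds are commensurable. It follows that a closed hyperbolic $3$-manifold is determined by the bi-Lipschitz class of the quantum compact metric space which Connes associated with its fundamental group. We also show that the isometry group of this quantum space is an extension of a group of isometries of the manifold by the group of characters.
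\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A word length $\ell$ on a finitely generated group $\Gamma$ acts on $\ell^2(\Gamma)$ as a multiplication operator $D_\ell$. Connes \cite{Connes89} used $D_\ell$ as a Dirac operator for the reduced C*-algebra $C^*_r(\Gamma)$, and the seminorm $\Lip_\ell(a)=\|[D_\ell,a]\|$ as a Lipschitz constant. When $\Gamma$ is hyperbolic, Ozawa and Rieffel \cite{OR} proved that $(C^*_r(\Gamma),\Lip_\ell)$ is a quantum compact metric space. Such spaces come with natural notions of Lipschitz morphism and bi-Lipschitz isomorphism \cite{Lat16}, and their isometry groups are compact \cite{BCFL}. In this paper we ask how much of $\Gamma$ this structure remembers when $\Gamma$ is the fundamental group of a closed hyperbolic $3$-manifold.

\medskip

This is the metric form of Connes' rigidity problem \cite{Connes94}, which asks for an analogue of the theorems of Mostow and Margulis for the operator algebras of groups. In its strong form, the expected conclusion is that an isomorphism between two group factors is given by a group isomorphism, a character and a unitary. Cowling and Haagerup \cite{CH} recovered $n$ from the factor of a lattice in $\mathrm{Sp}(n,1)$. The first groups determined by their factors were found by Ioana, Popa and Vaes \cite{IPV}, and the first ones with property (T) by Chifan, Ioana, Osin and Sun \cite{CIOS}. Property (T) alone does not suffice, see \cite{Zhou}. On the other hand, the recent preprints \cite{OAI1,OAI2} establish rigidity, and describe all bifinite correspondences, for lattices with property (T), including the quaternionic and Cayley lattices of rank one.

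These results do not apply to lattices in $\Isom(\HH)$, which have the Haagerup property. Coarse invariants do not help either, since all cocompact lattices in $\Isom(\HH)$ are quasi-isometric, and are measure equivalent through bounded cocycles. The closest result we know for these groups belongs to ergodic theory: Bader, Furman and Sauer \cite{BFS} proved a form of Mostow rigidity for measure equivalences whose cocycles are integrable. We borrow their hypothesis, in the following form.

Write $\lambda_g$ and $v_k$ for the canonical unitaries of $L(\Gamma)$ and $L(\Lambda)$. A unital normal $*$-morphism $\varphi:L(\Gamma)\to M_n(L(\Lambda))$ is an \emph{integrable embedding} if the Fourier coefficients of $u_g=\varphi(\lambda_g)$ satisfy
\begin{equation}\label{eq:integrable}
\forall g\in\Gamma\qquad \sum_{k\in\Lambda}\ell(k)\,\|\widehat{u_g}(k)\|_2^2<\infty .
\end{equation}
This asks for half a derivative in $L^2$, and it does not depend on the word length $\ell$ on $\Lambda$. Nothing is assumed about the index or the relative commutant of the range. Our first main result describes all such embeddings.

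\begin{theorem*}[Theorem \ref{thm:main} and Corollary \ref{cor:factors}]
Let $\Gamma$ and $\Lambda$ be the fundamental groups of closed hyperbolic $3$-manifolds $N_\Gamma$ and $N_\Lambda$.
\begin{enumerate}
\item Every integrable embedding $\varphi:L(\Gamma)\to L(\Lambda)$ has the form
\begin{equation}\label{eq:grouplike}
\varphi(\lambda_g)=\chi(g)\,w^*v_{\theta(g)}w ,
\end{equation}
where $\theta$ is an isomorphism of $\Gamma$ onto a finite index subgroup of $\Lambda$, $\chi$ is a character of $\Gamma$, and $w\in L(\Lambda)$ is a unitary. Thus $N_\Gamma$ covers $N_\Lambda$, and the two manifolds are isometric if $\varphi$ is onto.
\item There is an integrable embedding $L(\Gamma)\to M_n(L(\Lambda))$ for some $n$ if and only if $N_\Gamma$ and $N_\Lambda$ have a common finite cover.
\end{enumerate}
\end{theorem*}

As with Mostow's theorem, the conclusion fails for closed surfaces (Example \ref{ex:surface}). We do not decide whether \eqref{eq:integrable} can be dropped. It holds automatically for Lipschitz morphisms, however, and this gives our second main result, which solves the metric rigidity problem for these groups.

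\begin{theorem*}[Theorems \ref{thm:lipschitz} and \ref{thm:iso}]
Let $\Gamma$ and $\Lambda$ be as above, with arbitrary word lengths $\ell'$ and $\ell$.
\begin{enumerate}
\item Every unital Lipschitz morphism $(C^*_r(\Gamma),\Lip_{\ell'})\to(C^*_r(\Lambda),\Lip_\ell)$ has the form \eqref{eq:grouplike} with $w\in C^*_r(\Lambda)$. If these two spaces are bi-Lipschitz isomorphic, then $N_\Gamma$ and $N_\Lambda$ are isometric.
\item The isometry group of $(C^*_r(\Lambda),\Lip_\ell)$ satisfies
\[
\Hom(\Lambda,\T)\subseteq\ISO(C^*_r(\Lambda),\Lip_\ell)\hookrightarrow\Hom(\Lambda,\T)\rtimes\Isom(N_\Lambda).
\]
It is a compact Lie group whose dimension is the first Betti number of $N_\Lambda$.
\end{enumerate}
\end{theorem*}

The proof has four steps. We regard the basis $(v_k)$ as an operator valued point of $\HH$, and we move this point with the unitaries $u_g$. In Section \ref{sec:boundary} we show that it converges, along almost every ray, to a spectral measure on the sphere at infinity. In Section \ref{sec:rigidity} we first compare a Hilbert--Schmidt estimate for commutators with the Poincar\'e inequality on large spheres, and thereby lift these spectral measures to the space of horospheres. Next, ergodicity shows that any two of the lifts satisfy an exact quadratic relation. Finally, a Hilbert--Schmidt kernel can be carried by this quadric only if the spectral measures have atoms. The corresponding eigenvectors form the unitary $w$.

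Several of these ideas have classical models. The second step plays the role of absolute continuity in Mostow's proof \cite{Mostow}, and the third adapts Sullivan's use of ergodicity on pairs of boundary points \cite{Sullivan}. Measuring regularity by the size of commutators is the principle of Connes' quantized calculus \cite{Connes94}. For boundary methods in the study of group factors, see \cite{DP,Houdayer} and their references. Section \ref{sec:applications} contains the applications.

\section{The Boundary Map of an Integrable Embedding}\label{sec:boundary}

In this section we fix the setting, prove the one estimate in which integrability is used, and construct the boundary map.

\subsection{The Setting}

Let $q(x,y)=x_0y_0-x_1y_1-x_2y_2-x_3y_3$ on $\R^4$. We use the model $\HH=\{x:q(x,x)=1,\ x_0>0\}$, in which $\cosh d(x,y)=q(x,y)$, with base point $o=(1,0,0,0)$. Let $\Ball$ be the closed unit ball of $\R^3$, and let $\Sph$ be its boundary, with normalized area measure $d\xi$. We set
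\[
\widehat\Cone\coloneqq\{e^r(1,z):r\in\R,\ z\in\Ball\},\qquad
\Cone\coloneqq\{e^r(1,z):r\in\R,\ z\in\Sph\},
\]
and we use $(z,r)$ as coordinates on these cones. The light cone $\Cone$ parametrizes the horospheres. The isometries of $\HH$ act linearly on both cones and projectively on $\Ball$. For an isometry $k$ we write $|k|=d(o,ko)$, and we note that
\begin{equation}\label{eq:beta}
r\circ k^{-1}=r+\beta_k(z),\quad\text{where }\beta_k(z)\coloneqq\log q(ko,(1,z))\text{ is continuous on }\Ball .
\end{equation}
For $\xi\in\Sph$, let $\sigma_\xi(t)=(\cosh t,\xi\sinh t)$, and define $c(\gamma,\xi)$ by $\gamma(1,\xi)=e^{c(\gamma,\xi)}(1,\gamma\xi)$. Then
\begin{gather}
\lim_{t\to\infty}d\big(\gamma\sigma_\xi(t),\sigma_{\gamma\xi}(t+c(\gamma,\xi))\big)=0,\label{eq:rays}\\
1-\gamma\xi\cdot\gamma\eta=e^{-c(\gamma,\xi)-c(\gamma,\eta)}(1-\xi\cdot\eta).\label{eq:conformal}
\end{gather}

\begin{hypothesis}\label{hyp}
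The groups $\Gamma$ and $\Lambda$ are torsion-free cocompact discrete subgroups of $\Isom(\HH)$. We write $\M=L(\Lambda)$ and $\M_n=M_n(\M)$. The map $\varphi:L(\Gamma)\to\M_n$ is an integrable embedding, and $u_g=\varphi(\lambda_g)$.
\end{hypothesis}

This hypothesis is in force until the end of Section \ref{sec:rigidity}. By cocompactness, we may replace $\ell(k)$ by $1+|k|$ in \eqref{eq:integrable}.

\begin{convention}
Inner products are linear in the first variable. The letter $C$ denotes constants which may change from line to line. Identities between measurable fields hold almost everywhere.
\end{convention}

\begin{notation}
Let $\tau$ be the trace of $\M$, and let $\Tr$ be the trace of $\M_n$ with $\Tr(1)=n$. We view the elements of $\Hil\coloneqq\ell^2(\Lambda)^n=L^2(\M)^n$ as rows. Then $\M$ acts on the left, and its commutant consists of the operators $R(x)a=ax$ with $x\in\M_n$. For $a,b\in\Hil$ we have $ab^*\in L^1(\M)$, $b^*a\in L^1(\M_n)$ and
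\[
\ip ab=\tau(ab^*)=\Tr(b^*a).
\]
A vector $a$ is \emph{bounded} if it lies in $\M^n$, and then $\|a\|_\infty$ is its operator norm. The operators $\rho_g\coloneqq R(u_g^*)$ form a unitary representation of $\Gamma$.

For $h\in\Lambda$, write $ho=e^{r_h}(1,z_h)$, so that $r_h=\log\cosh|h|$. On $\Hil=\ell^2(\Lambda;\C^n)$, let $D$ be multiplication by $r_h$. For $f\in C(\Ball)$, let $Q(f)$ be multiplication by $f(z_h)$, and let $Q_g(f)\coloneqq\rho_gQ(f)\rho_g^*$.
\end{notation}

Since $L(\Gamma)$ is a II$_1$ factor, the vectors $u_g/\sqrt n$ are orthonormal in $L^2(\M_n)$. Hence $\sum_g|\ip{au_g}{b}|^2\leq n\|a\|_\infty^2\|b\|^2$ whenever $a$ is bounded. In particular $au_g\to0$ weakly as $g\to\infty$, and for every Hilbert--Schmidt operator $Y$ on $\Hil$,
\begin{equation}\label{eq:bessel}
\sum_{g\in\Gamma}\|Y(au_g)\|^2\leq n\|a\|_\infty^2\|Y\|_{\HS}^2 .
\end{equation}

We will use the following known results.
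\begin{enumerate}
\item[(F1)] Let $\Gamma$ act unitarily on a separable Hilbert space. Every bounded measurable equivariant map from $\Sph\times\Sph$ to this space is essentially constant \cite{BM}.
\item[(F2)] If $G$ is a hyperbolic group, then the relative commutant of a diffuse von Neumann subalgebra of $L(G)$ is injective \cite{Ozawa}.
\item[(F3)] The action of $\Lambda$ on $\Sph$ is topologically amenable \cite{Adams}. Hence the full crossed product $C(\Sph)\rtimes\Lambda$ is nuclear.
\item[(F4)] Let $s\mapsto V_s$ be a strongly continuous family of unitaries, defined near $0\in\R$, with $V_0=1$ and $V_sV_t\in\T V_{s+t}$. After multiplication by a continuous phase, it agrees near $0$ with a strongly continuous one-parameter unitary group \cite{Bargmann}.
\end{enumerate}

The relative commutant $\mathfrak Z\coloneqq\varphi(L(\Gamma))'\cap\M_n$ is atomic. Indeed, $\M_n$ is a direct summand of $L(G)$, where $G$ is the product of $\Lambda$ with a suitable finite group. If $e\mathfrak Z$ were diffuse for a nonzero central projection $e$ of $\mathfrak Z$, then (F2), applied to $e\mathfrak Z\oplus(1-e)L(G)(1-e)$, would make $\varphi(L(\Gamma))e\cong L(\Gamma)$ injective. This is impossible because $\Gamma$ is not amenable.

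\begin{notation}
We fix a minimal projection $p\in\mathfrak Z$, and we set $\Kil\coloneqq\Hil p$. A field of operators $Z(\xi)$ is \emph{equivariant} if $Z(\gamma\xi)=\rho_\gamma Z(\xi)\rho_\gamma^*$ for all $\gamma\in\Gamma$.
\end{notation}

\begin{lemma}\label{lem:scalar}
A bounded measurable equivariant field $Z:\Sph\to\mathcal B(\Kil)$ which commutes with all the $v_k$ is a constant scalar.
\end{lemma}

\begin{proof}
We have $Z(\xi)=R(x(\xi))$ with $x(\xi)\in p\M_np$ and $x(\gamma\xi)=u_\gamma x(\xi)u_\gamma^*$. By (F1), applied to the conjugation action on $L^2(\M_n)$, the map $x$ is constant. Its value lies in $p\mathfrak Zp=\C p$.
\end{proof}

\subsection{A Commutator Estimate}

\begin{lemma}\label{lem:commutator}
Let $f$ be a coordinate function on $\Ball$, let $s\in\Gamma$, and set $T^s\coloneqq[Q(f),R(u_s)]$. For all $t\geq1$ and $K\in\R$, we can write $T^s=T_0^s+T_1^s+T_2^s$, where
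\begin{enumerate}
\item $\|T_0^s\|\leq9e^{-t}$,
\item $\|T_1^s\|_\HS^2\leq Ct\sum_{|k|>K}(1+|k|)\|\widehat{u_s}(k)\|_2^2$,
\item $|\ip{T_2^sa}{b}|\leq C_K\|e^{-D/2}a\|\,\|e^{-D/2}b\|$ for all $a,b\in\Hil$, and $T_2^s=0$ if $K<0$.
\end{enumerate}
The constants do not depend on $t$, and $C$ does not depend on $K$.
\end{lemma}

\begin{proof}
For $h,k\in\Lambda$, let $j(h,k)=\frac12(|h|+|hk|-|k|)\geq0$. Then
\begin{equation}\label{eq:visual}
|z_h-z_{hk}|^2\leq2(1-z_h\cdot z_{hk})=\frac{2\cosh|k|}{\cosh|h|\cosh|hk|}\leq9e^{-2j(h,k)} .
\end{equation}
The number $j(h,k)$ is the Gromov product of $o$ and $ko$ seen from $h^{-1}o$. Up to a bounded error, it is the distance from $h^{-1}o$ to the segment $[o,ko]$. A ball of radius $i$ contains at most $Ce^{2i}$ points of $\Lambda o$, so
\begin{equation}\label{eq:count}
\#\{h\in\Lambda:j(h,k)\leq i\}\leq C(1+|k|)e^{2i}.
\end{equation}

Let $\varepsilon=e^{-t}$, and let $e_i$ be the spectral projection of $Q(f)$ for $[i\varepsilon,(i+1)\varepsilon)$. Set $T_0^s=\sum_{|i-i'|\leq1}e_iT^se_{i'}$. Each term equals $e_i[Q(f)-i\varepsilon,R(u_s)]e_{i'}$ and has norm at most $3\varepsilon$. The terms lie on three block diagonals, which proves (1).

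The $(hk,h)$ entry of $T^s$ is right multiplication by the matrix $(f(z_{hk})-f(z_h))\widehat{u_s}(k)$. The corresponding entry of $T^s-T_0^s$ is either the same or zero. It is zero unless $|f(z_{hk})-f(z_h)|\geq\varepsilon$, which forces $j(h,k)\leq t+2$ by \eqref{eq:visual}. Let $T_1^s$ consist of the entries of $T^s-T_0^s$ with $|k|>K$, and let $T_2^s$ consist of the others. By \eqref{eq:count},
\[
\sum_{h:\,j(h,k)\leq t+2}e^{-2j(h,k)}\leq Ct(1+|k|),
\]
and (2) follows. Finally, $e^{-j(h,k)}\leq e^{|k|/2}e^{-r_h/2}e^{-r_{hk}/2}$, and only finitely many $k$ occur in $T_2^s$. So (3) follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Convergence at Infinity}

\begin{notation}
Choose $d_0>0$ and a Borel map $x\mapsto g(x)$ from $\HH$ to $\Gamma$ with $d(x,g(x)o)\leq d_0$. Let $S\coloneqq\{s\in\Gamma:|s|\leq2d_0+1\}$, so that $g(x')\in g(x)S$ whenever $d(x,x')\leq1$. For each integer $m\geq1$, let $g_m(\xi)\coloneqq g(\sigma_\xi(m))$, and let $\mu_m$ be the distribution of $g_m$ on $\Gamma$.
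\end{notation}

A ball of fixed radius at distance $m$ from $o$ subtends an angle $O(e^{-m})$. Hence
\begin{equation}\label{eq:shadow}
\mu_m(g)\leq Ce^{-2m},\quad\text{and}\quad\mu_m(g)=0\text{ unless }\big||g|-m\big|\leq d_0 .
\end{equation}

\begin{theorem}\label{thm:boundary}
For almost every $\xi\in\Sph$ and all $f\in C(\Ball)$, the operators $Q_g(f)$ have a strong limit $P_\xi(f)$ as $go$ tends to infinity within bounded distance of the ray $\sigma_\xi$. Moreover:
\begin{enumerate}
\item $P_\xi$ factors through a unital representation of $C(\Sph)$;
\item $v_kP_\xi(f)v_k^*=P_\xi(f\circ k^{-1})$ for $k\in\Lambda$, and $\xi\mapsto P_\xi(f)$ is equivariant;
\item $P_\xi$ commutes with $R(p)$, and its restriction to $\Kil$ is not essentially constant in $\xi$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f$ be a coordinate function, $s\in\Gamma$, and $a$ a bounded vector. We have $Q_{gs}(f)-Q_g(f)=\rho_{gs}T^s\rho_g^*$. Apply Lemma \ref{lem:commutator} with $t=m$ and $K<0$. By \eqref{eq:integrable}, \eqref{eq:bessel} and \eqref{eq:shadow},
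\begin{align*}
\int_\Sph\big\|\big(Q_{g_m(\xi)s}(f)-Q_{g_m(\xi)}(f)\big)a\big\|\,d\xi
&\leq9e^{-m}\|a\|+\Big(\sum_g\mu_m(g)\|T_1^s(au_g)\|^2\Big)^{1/2}\\
&\leq C\sqrt m\,e^{-m}.
\end{align*}
So for almost every $\xi$, the integrands are summable in $m$, for all $s$ and for all $a$ in a countable dense set. Since $g_{m+1}(\xi)\in g_m(\xi)S$, the sequence $Q_{g_m(\xi)}(f)$ converges strongly. If $go$ stays within bounded distance of $\sigma_\xi$, then $g=g_m(\xi)s$ with $s$ in a finite set, so $Q_g(f)$ has the same limit. The Stone--Weierstrass theorem extends the convergence to all of $C(\Ball)$, and the limit is a unital $*$-morphism. If $f$ vanishes on $\Sph$, then $Q(f)$ is compact, so $P_\xi(f)=0$. This proves (1). Assertion (2) follows from $v_kQ(f)v_k^*=Q(f\circ k^{-1})$, from $Q_{\gamma g}=\rho_\gamma Q_g\rho_\gamma^*$, and from \eqref{eq:rays}.

For bounded $a,b$ and $x\in\M_n$, we have
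\[
|\ip{[Q(f),R(x)](au_g)}{bu_g}|\leq2\|f\|_\infty\|a\|_\infty\|b\|_\infty\|x\|_2 .
\]
If $x$ has finite support, the commutator is compact by \eqref{eq:visual}, and the left side tends to $0$ as $g\to\infty$. By density it tends to $0$ for every $x$. For $x=p$, which commutes with $u_g$, we obtain $[P_\xi(f),R(p)]=0$.

Suppose that $P_\xi|_\Kil$ equals a fixed representation $P$ almost everywhere. By (F3), the von Neumann algebra generated on $\Kil$ by $P$ and the $v_k$ is injective, and hence so is its commutant. This commutant lies in the finite algebra $R(p\M_np)$, and it contains $R(\varphi(L(\Gamma))p)$ by equivariance. Therefore $L(\Gamma)$ is injective, a contradiction.
\end{proof}

From now on, $P_\xi$ denotes the restriction to $\Kil$, and also its spectral measure.

\section{Horospheres and Rigidity}\label{sec:rigidity}

We now lift $P_\xi$ from the sphere to the light cone, and we prove that the lift is atomic.

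\subsection{Comparison of Lengths}

The next lemma says that, with positive probability, $\varphi$ preserves the distance to the base point up to a bounded additive error.

\begin{lemma}\label{lem:mass}
There exist a bounded vector $a\in\Kil$ and numbers $J,c_0>0$ such that, for all large $N$, at least $N/2$ integers $m\in[1,N]$ satisfy
\[
\kappa_m\coloneqq\sum_g\mu_m(g)\,\|1_{[-J,J]}(D-m)(au_g)\|^2\geq c_0 .
\]
\end{lemma}

\begin{proof}
Every function $F$ on $\Gamma$ satisfies the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
\iint|F(g_m(\xi))-F(g_m(\eta))|\,d\xi\,d\eta\leq Ce^m\sum_{s\in S}\sum_g\mu_m(g)|F(gs)-F(g)| .
\end{equation}
To see this, join $\xi$ to $\eta$ by at most $Ce^m$ steps of angle at most $e^{-m}$. Each step changes $g_m$ by right multiplication by an element of $S$. Apply the triangle inequality to each rotation of this chain, and average over $\mathrm{SO}(3)$.

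By Theorem \ref{thm:boundary}, there are a coordinate function $f$ and bounded vectors $a,b\in\Kil$ such that $\ip{P_\xi(f)a}{b}$ is not essentially constant. Take $F(g)=\ip{Q_g(f)a}{b}$. The left side of \eqref{eq:poincare} then has a positive limit, and $F(gs)-F(g)=\ip{T^s(au_g)}{bu_{gs}}$. So there is $\delta>0$ such that, for all large $m$,
\begin{equation}\label{eq:lower}
3\delta\leq e^m\sum_{s\in S}\sum_g\mu_m(g)|\ip{T^s(au_g)}{bu_{gs}}| .
\end{equation}

We use one decomposition from Lemma \ref{lem:commutator} for all $m\leq N$, with $t=N+A$. The operators $T_0^s$ contribute at most $Ce^{-A}$ to \eqref{eq:lower}. We fix $A>0$ so that this is at most $\delta$. By \eqref{eq:shadow}, the operators $T_1^s$ contribute at most
\[
\varepsilon_m\coloneqq C\Big(\sum_{s\in S}\sum_{g:\,\mu_m(g)>0}\|T_1^s(au_g)\|^2\Big)^{1/2}.
\]
Each $g$ occurs here for a bounded number of values of $m$. Thus \eqref{eq:bessel} gives
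\[
\sum_{m\leq N}\varepsilon_m^2\leq C(N+A)\sum_{s\in S}\sum_{|k|>K}(1+|k|)\|\widehat{u_s}(k)\|_2^2 .
\]
By \eqref{eq:integrable}, we can fix $K$ so that the right side is at most $\delta^2N/4$ for all $N\geq A$. Then $\varepsilon_m>\delta$ for at most $N/4$ values of $m$. Consequently, when $N$ is large, the operators $T_2^s$ contribute at least $\delta$ to \eqref{eq:lower} for at least $N/2$ values of $m$. For these values,
\begin{equation}\label{eq:third}
\delta^2\leq Ce^{2m}\Big(\sum_g\mu_m(g)\|e^{-D/2}(au_g)\|^2\Big)\Big(\sum_{s\in S}\sum_g\mu_m(g)\|e^{-D/2}(bu_{gs})\|^2\Big).
\end{equation}

Let $J\geq0$, and split both sums according to the spectrum of $D$. The part $D>m+J$ contributes at most $Ce^{-m-J}$. By \eqref{eq:bessel} and \eqref{eq:shadow}, the part $D<m-J$ contributes at most
\[
Ce^{-2m}\sum_{r_h<m-J}e^{-r_h}\leq Ce^{-m-J}.
\]
Taking $J=0$ shows that the second sum in \eqref{eq:third} is at most $Ce^{-m}$. For any $J$, the first sum is at most $Ce^{-m-J}+e^{J-m}\kappa_m$. Hence $\delta^2\leq C(e^{-J}+e^J\kappa_m)$, with $C$ independent of $J$, $m$ and $N$. It remains to choose $J$ large.
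\end{proof}

\subsection{Lifting to the Light Cone}

A measurable field of operators on $\Kil$ acts on $L^2(\Sph;\Kil)$, and we then omit the variable $\xi$.

\begin{definition}
A section $a\in L^2(\Sph;\Kil)$ is \emph{tame} if there is a constant $C_a$ such that, for all finitely supported families $(f_k)_{k\in\Lambda}$ in $C(\Ball)$,
\[
\Big\|\sum_kv_kP(f_k)a\Big\|^2\leq C_a\sum_k\|f_k\|_\infty^2 .
\]
\end{definition}

\begin{theorem}\label{thm:lift}
There is a measurable field of spectral measures $\Pi_\xi$ on $\Cone$, acting on $\Kil$, whose images on $\Sph$ are the $P_\xi$, and such that:
\begin{enumerate}
\item $v_k\Pi_\xi(U)v_k^*=\Pi_\xi(kU)$ for all $k\in\Lambda$ and all Borel sets $U$;
\item $\rho_\gamma\Pi_\xi(U)\rho_\gamma^*=\Pi_{\gamma\xi}(e^{-c(\gamma,\xi)}U)$ for all $\gamma\in\Gamma$ and all Borel sets $U$;
\item for every open $U\subseteq\Cone$, the range of $\Pi(U)$ contains a dense set of tame sections.
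\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: a positive operator valued measure.}
Choose a smooth compactly supported function $\omega\geq0$ on $\HH$ which is positive on the closed ball of radius $d_0+1$ about $o$, and which satisfies $\sum_{g\in\Gamma}\omega(g^{-1}x)=1$. For $F\in C_0(\widehat\Cone)$, let $Q^t(F)$ be multiplication by $F(e^{-t}ho)$ on $\Hil$. We define operators on $\Kil$ by
\[
E^N_\xi(F)\coloneqq\frac1N\int_0^N\sum_g\omega(g^{-1}\sigma_\xi(t))\,R(p)\rho_gQ^t(F)\rho_g^*R(p)\,dt .
\]
Along a subsequence, $E^N(F)$ converges weak* in $L^\infty(\Sph)\mathbin{\overline\otimes}\mathcal B(\Kil)$ for every $F$. By separability, the limit is given by a field of positive contractions $E_\xi:C_0(\widehat\Cone)\to\mathcal B(\Kil)$. For $f\in C(\Ball)$, $k\in\Lambda$ and $\gamma\in\Gamma$, we have
\begin{equation}\label{eq:E}
\begin{gathered}
E_\xi(fF)=P_\xi(f)E_\xi(F)=E_\xi(F)P_\xi(f),\\
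v_kE_\xi(F)v_k^*=E_\xi(F\circ k^{-1}),\qquad
\rho_\gamma E_\xi(F)\rho_\gamma^*=E_{\gamma\xi}\big(F(e^{c(\gamma,\xi)}\,\cdot\,)\big).
\end{gathered}
\end{equation}
The first line follows from $Q^t(fF)=Q(f)Q^t(F)$ and from the strong convergence in Theorem \ref{thm:boundary}. The identity for $v_k$ already holds for $E^N$. By \eqref{eq:rays}, the identity for $\rho_\gamma$ holds for $E^N$ up to a bounded error which tends to $0$ in norm for each $\xi$. It passes to the limit because $\xi\mapsto F(e^{c(\gamma,\xi)}\,\cdot\,)$ is norm continuous, and so is a uniform limit of finite sums of elementary tensors. We extend $E_\xi$ and \eqref{eq:E} to bounded Borel functions $F$.

Take $a$ and $J$ from Lemma \ref{lem:mass}. Let $\psi\geq0$ be a compactly supported continuous function of $r$ which equals $1$ on $[-J-1,J+1]$. For $t\in[m,m+1]$, the weight $\omega(g_m(\xi)^{-1}\sigma_\xi(t))$ is bounded below by a positive constant. Lemma \ref{lem:mass} therefore gives
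\begin{equation}\label{eq:nonzero}
\int_\Sph\ip{E_\xi(\psi)a}{a}\,d\xi>0 .
\end{equation}

\emph{Step 2: a spectral measure.}
For $s\in\R$, let $Y_s(\xi)\coloneqq E_\xi(e^{isr})$. The family $Y_s$ is strongly continuous on $L^2(\Sph;\Kil)$, by Kadison's inequality and dominated convergence. By \eqref{eq:beta} and \eqref{eq:E}, it commutes with $P$ and satisfies
\begin{equation}\label{eq:Y}
v_kY_sv_k^*=P(e^{is\beta_k})Y_s,\qquad\rho_\gamma Y_s(\xi)\rho_\gamma^*=e^{isc(\gamma,\xi)}Y_s(\gamma\xi).
\end{equation}
Lemma \ref{lem:scalar} shows that $Y_0$, $Y_s^*Y_s$ and $Y_sY_s^*$ are scalars, and $Y_0>0$ by \eqref{eq:nonzero}. So for small $s$, the operators $V_s\coloneqq Y_s/\|Y_s\|$ form a strongly continuous family of unitaries. By \eqref{eq:Y} and Lemma \ref{lem:scalar} again, $V_sV_tV_{s+t}^*$ is a scalar.

By (F4), there is a one-parameter group $e^{isB}$ which is a scalar multiple of $Y_s$ for each small $s$. This group is decomposable, commutes with $P$, and satisfies the relations \eqref{eq:Y} for all $s$, since these relations are multiplicative in $s$. Write $B=\int^\oplus B_\xi\,d\xi$, and let $\Pi_\xi$ be the joint spectral measure of $P_\xi$ and $B_\xi$ on $\Sph\times\R=\Cone$. Testing on the functions $f(z)e^{isr}$ gives (1) and (2).

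\emph{Step 3: tame sections.}
The section $a_0\coloneqq E(\psi)a$ is nonzero by \eqref{eq:nonzero}. We claim that it is tame. Given $(f_k)$, let $X_t=\sum_kv_kQ(f_k)\psi(D-t)$. Then
\[
\|X_t\|_\HS^2=n\sum_h\psi(r_h-t)^2\sum_k|f_k(z_h)|^2\leq Ce^{2t}\sum_k\|f_k\|_\infty^2 .
\]
By \eqref{eq:E}, the section $\sum_kv_kP(f_k)a_0$ is a weak limit of the averages of $R(p)\rho_gX_t(au_g)$, taken with the weights which define $E^N$. As in \eqref{eq:shadow}, we have $\int\omega(g^{-1}\sigma_\xi(t))\,d\xi\leq Ce^{-2t}$. Convexity of the squared norm and \eqref{eq:bessel} now give
\[
\Big\|\sum_kv_kP(f_k)a_0\Big\|^2\leq C\sup_{t\geq0}e^{-2t}\sum_g\|X_t(au_g)\|^2\leq C\sum_k\|f_k\|_\infty^2 .
\]

The tame sections form a vector space. It is stable under $L^\infty(\Sph)$, under the operators $v_k$ and $P(f)$, and under the maps $a\mapsto\rho_\gamma a(\gamma^{-1}\,\cdot\,)$. The projection onto its closure is therefore a nonzero field as in Lemma \ref{lem:scalar}. Hence tame sections are dense.

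Since $v_ke^{isB}=e^{isB}v_kP(e^{is\beta_k}\circ k)$, the operator $e^{isB}$ preserves tameness and the constant $C_a$. By Fourier inversion, $\phi(B)$ preserves tameness for $\phi\in C_c^\infty(\R)$. The sections $P(f)\phi(B)a$, where $a$ is tame and $f(z)\phi(r)$ restricts to a function on $\Cone$ supported in $U$, are total in the range of $\Pi(U)$. This proves (3).
\end{proof}

\subsection{A Zero-One Law}

For $x,y\in\Cone$ we have $q(x,y)\geq0$, with equality exactly when $x$ and $y$ are proportional. Call a pair $(U,V)$ of relatively compact open subsets of $\Cone$ \emph{admissible} if $q>0$ on $\overline U\times\overline V$. The map $(x,y)\mapsto(x+y)/\sqrt{2q(x,y)}$ sends $\{q>0\}$ continuously and equivariantly to $\HH$. So for any two admissible pairs, only finitely many $k\in\Lambda$ satisfy
\begin{equation}\label{eq:meet}
(kU_1\times kV_1)\cap(U_2\times V_2)\neq\emptyset .
\end{equation}
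We fix a countable base $\mathscr U$ of relatively compact open subsets of $\Cone$ which is closed under finite unions. If $\overline U\times\overline V$ lies in an open set $O\subseteq\Cone\times\Cone$, then $U$ and $V$ can be enlarged to members of $\mathscr U$ with the same property.

\begin{lemma}\label{lem:parseval}
The following holds for almost every $(\xi,\eta)$. If $(U_i,V_i)$ is admissible, $a_i\in\Pi_\xi(U_i)\Kil$ and $b_i\in\Pi_\eta(V_i)\Kil$ for $i=1,2$, then $b_i^*a_i\in L^2(\M_n)$ and
\begin{equation}\label{eq:parseval}
\ip{b_1^*a_1}{b_2^*a_2}=\sum_{k\in\Lambda}\ip{v_ka_1}{a_2}\ip{b_2}{v_kb_1},
\end{equation}
where only the $k$ satisfying \eqref{eq:meet} contribute. Moreover, $\Pi_\xi(U)\Pi_\eta(V)$ is a Hilbert--Schmidt operator for every admissible pair $(U,V)$.
\end{lemma}

\begin{proof}
For a tame section $a$, let $m_a=\int a(\xi)a(\xi)^*d\xi\in L^1(\M)$. Taking constant functions $f_k$, we get $\tau(x^*x\,m_a)\leq C_a\tau(x^*x)$ for $x\in\C\Lambda$. By Kaplansky's density theorem, $m_a\leq C_a$. For tame $a$ and $b$, monotone convergence then gives
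\[
\iint\|b(\eta)^*a(\xi)\|_2^2\,d\xi\,d\eta=\tau(m_am_b)<\infty .
\]
We polarize in $a$ and in $b$. For tame sections $a_i$ and $b_i$, the elements $x=\int a_1a_2^*$ and $y=\int b_2b_1^*$ lie in $\M$, and
\[
\iint\ip{b_1(\eta)^*a_1(\xi)}{b_2(\eta)^*a_2(\xi)}\,d\xi\,d\eta=\tau(xy)=\sum_k\tau(v_kx)\tau(v_k^*y).
\]
This is the integral of \eqref{eq:parseval}.

Suppose that $a_i$ and $b_i$ lie in the ranges of $\Pi(U_i)$ and $\Pi(V_i)$. By Theorem \ref{thm:lift}(1), the sum then runs over the finite set given by \eqref{eq:meet}. We may multiply $a_1$ and $b_2$ by arbitrary elements of $L^\infty(\Sph)$, so \eqref{eq:parseval} holds at almost every $(\xi,\eta)$ for the values of these sections. By Theorem \ref{thm:lift}(3), countably many tame sections have values which are dense in $\Pi_\xi(U)\Kil$, for all $U\in\mathscr U$ and almost all $\xi$. On the spans of these values, \eqref{eq:parseval} gives $\|b^*a\|_2\leq C\|a\|\|b\|$. Since $(a,b)\mapsto b^*a$ is continuous into $L^1(\M_n)$, the first assertion follows by density.

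For an admissible pair $(U,V)$, let $a_i\in\Pi_\xi(U)\Kil$ and $b_i\in\Pi_\eta(V)\Kil$ be finitely many vectors. By \eqref{eq:parseval},
\[
\Big|\sum_i\ip{a_i}{b_i}\Big|\leq\sqrt n\,\Big\|\sum_ib_i^*a_i\Big\|_2\leq C\Big\|\sum_ia_i\otimes\overline{b_i}\Big\|_{\Kil\otimes\overline\Kil}.
\]
This says that $\Pi_\xi(U)\Pi_\eta(V)$ is Hilbert--Schmidt.
\end{proof}

Let $\nu_\xi$ be a finite measure on $\Cone$ with the same null sets as $\Pi_\xi$.

\begin{lemma}\label{lem:quadric}
There exists $\lambda>0$ such that, for a set of pairs $(\xi,\eta)$ of positive measure, $\nu_\xi\times\nu_\eta$ gives positive mass to
\[
Z_{\xi,\eta}\coloneqq\{(x,y)\in\Cone\times\Cone:q(x,y)=\lambda(1-\xi\cdot\eta)\}.
\]
\end{lemma}

\begin{proof}
Let $I\subseteq(0,\infty)$ be an open interval with rational endpoints. For $\xi\neq\eta$, let $\mathscr L_I(\xi,\eta)\subseteq pL^2(\M_n)p$ be the closed span of the products $b^*a$, where $a\in\Pi_\xi(U)\Kil$, $b\in\Pi_\eta(V)\Kil$, and $(U,V)$ is an admissible pair with
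\begin{equation}\label{eq:window}
q(\overline U\times\overline V)\subseteq(1-\xi\cdot\eta)\,I .
\end{equation}
It suffices to use $U,V\in\mathscr U$, so this field of subspaces is measurable. By \eqref{eq:conformal} and Theorem \ref{thm:lift}(2),
\[
\mathscr L_I(\gamma\xi,\gamma\eta)=u_\gamma\mathscr L_I(\xi,\eta)u_\gamma^* .
\]
By (F1), the orthogonal projection of the vector $p$ onto $\mathscr L_I(\xi,\eta)$ is essentially constant. It commutes with every $u_\gamma$, so it lies in $L^2(p\mathfrak Zp)=\C p$. Being a projection of $p$, it equals $0$ or $p$. In the second case we call $I$ \emph{charged}.

Since $q$ is $\Lambda$-invariant, \eqref{eq:parseval} shows that $\mathscr L_I\perp\mathscr L_{I'}$ when $I\cap I'=\emptyset$. So any two charged intervals meet, and at most one positive number lies in charged intervals only. Let $\lambda$ be this number, or let $\lambda=1$ if there is none. If $I$ is not charged, then $\ip ab=\ip{b^*a}{p}=0$ for $a$ and $b$ as above. Thus $\Pi_\xi(U)\Pi_\eta(V)=0$ whenever \eqref{eq:window} holds for such an interval.

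Suppose that $\Pi_\xi(U)\Pi_\eta(V)=0$ for all admissible pairs. Then $P_\xi(A)P_\eta(A')=0$ for all disjoint compact sets $A,A'\subseteq\Sph$, and therefore $P_\xi=P_\eta$. By Theorem \ref{thm:boundary}(3), this fails for a set of pairs $(\xi,\eta)$ of positive measure. For almost every such pair, Lemma \ref{lem:parseval} provides a nonzero Hilbert--Schmidt operator $X=\Pi_\xi(U)\Pi_\eta(V)$ with $(U,V)$ admissible.

The product $\Pi_\xi\otimes\overline{\Pi_\eta}$ is a spectral measure on $\Cone\times\Cone$ which acts on the Hilbert--Schmidt operators. The scalar measure which it associates with $X$ is nonzero, is absolutely continuous with respect to $\nu_\xi\times\nu_\eta$, and is carried by $U\times V$. It gives mass $\|\Pi_\xi(U')\Pi_\eta(V')\|_\HS^2$ to a rectangle $U'\times V'\subseteq U\times V$. So it vanishes near each point of $(U\times V)\setminus Z_{\xi,\eta}$, and it is carried by $Z_{\xi,\eta}$.
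\end{proof}

\subsection{Atoms}

\begin{lemma}\label{lem:atoms}
For almost every $\xi$, the measure $\Pi_\xi$ is purely atomic. The group $\Lambda$ permutes its atoms freely, and the ranks of a set of orbit representatives add up to $\Tr(p)$.
\end{lemma}

\begin{proof}
We first claim that if $k\in\Lambda\setminus\{1\}$ and $x,y\in\Cone$, then $m\mapsto q(k^mx,y)$ is not a positive constant on $\Z$. The element $k$ is loxodromic. It has eigenvectors $x_\pm\in\Cone$ with eigenvalues $e^{\pm l}$, where $l>0$, and it acts isometrically on the spacelike plane orthogonal to them. Hence, for $m\geq0$,
\[
q(k^mx,y)=e^{ml}\,\frac{q(x,x_-)q(x_+,y)}{q(x_+,x_-)}+O(1).
\]
If this is bounded, then $x\in\R x_-$ or $y\in\R x_+$. In both cases $q(k^mx,y)=e^{-ml}q(x,y)$, which proves the claim. In particular, $\Lambda$ acts freely on $\Cone$.

Extend $\Pi_\xi$ by zero on $\Hil\ominus\Kil$, and let $\epsilon_1,\dots,\epsilon_n$ be the rows of $1\in\M_n$. The vectors $v_h\epsilon_i$ form an orthonormal basis of $\Hil$. So for every Borel set $W\subseteq\Cone$,
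\begin{equation}\label{eq:rank}
\operatorname{rank}\Pi_\xi(W)=\sum_{i=1}^n\sum_{h\in\Lambda}\ip{\Pi_\xi(h^{-1}W)\epsilon_i}{\epsilon_i}.
\end{equation}
If the translates of $W$ are pairwise disjoint, this is at most $\Tr(p)$, with equality when their union carries $\Pi_\xi$.

Now take $\xi\neq\eta$ as in Lemma \ref{lem:quadric}. A finite measure on $\R^4$ is a countable sum of measures, each of which is carried by an affine subspace and vanishes on the proper affine subspaces of it. (Remove the atoms, then the lines of positive mass, and so on.) Choose such components $\nu\leq\nu_\xi$ and $\nu'\leq\nu_\eta$, carried by affine subspaces $A$ and $A'$, with $(\nu\times\nu')(Z_{\xi,\eta})>0$. Let $\lambda'=\lambda(1-\xi\cdot\eta)>0$. By Fubini's theorem, for $y$ in a set of positive $\nu'$-measure, the affine subspace $\{x\in A:q(x,y)=\lambda'\}$ has positive $\nu$-measure, and so equals $A$. The points $y\in A'$ with this last property form an affine subspace, which must be $A'$. Thus $q=\lambda'$ on $A\times A'$.

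Both $A$ and $A'$ meet $\Cone$, so our claim shows that $kA\neq A$ for $k\neq1$. The set $W=(A\cap\Cone)\setminus\bigcup_{k\neq1}kA$ therefore has full $\nu$-measure, and its translates are pairwise disjoint. By \eqref{eq:rank}, the nonzero projection $\Pi_\xi(W)$ has finite rank. Hence $\Pi_\xi$ has an atom, and this holds for $\xi$ in a set of positive measure.

By the Lusin--Novikov theorem, the atoms of $\Pi_\xi$ can be enumerated measurably in $\xi$. The projection onto the atomic part is equivariant and commutes with the $v_k$. By Lemma \ref{lem:scalar}, it is the identity of $\Kil$. The last assertion now follows from \eqref{eq:rank}.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Assume Hypothesis \ref{hyp}. There exist a finite index subgroup $\Gamma_0\subseteq\Gamma$, a unitary $w\in\M_n$, and finitely many injective morphisms $\theta_j:\Gamma_0\to\Lambda$ and unitary representations $\pi_j:\Gamma_0\to\mathrm U(n_j)$, with $\sum_jn_j=n$, such that
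\[
\forall g\in\Gamma_0\qquad wu_gw^*=\bigoplus_jv_{\theta_j(g)}\otimes\pi_j(g).
\]
Each $\theta_j(\Gamma_0)$ has finite index in $\Lambda$. If $n=1$, then we may take $\Gamma_0=\Gamma$.
\end{theorem}

\begin{proof}
Let $\mathscr D_\xi$ be the set of nonzero projections $\Pi_\xi(\{x\})$, for $x\in\Cone$. By Lemma \ref{lem:atoms}, it is a closed set of Hilbert--Schmidt operators, made of finitely many orbits under conjugation by the $v_k$. The nonempty sets of this kind form a separable metric space for the Hausdorff distance, on which $\Gamma$ acts isometrically. By Theorem \ref{thm:lift}(2), we have $\mathscr D_{\gamma\xi}=\rho_\gamma\mathscr D_\xi\rho_\gamma^*$. So the distance from $\mathscr D_\xi$ to $\mathscr D_\eta$ is essentially constant, by (F1). Separability forces this constant to be $0$. Thus $\mathscr D_\xi$ is almost everywhere equal to one $\Gamma$-invariant set.

Write $1$ as a sum of minimal projections of $\mathfrak Z$, and apply the above to each of them. Their traces are positive integers by Lemma \ref{lem:atoms}, so there are finitely many. We obtain an orthogonal decomposition
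\[
\Hil=\bigoplus_j\bigoplus_{h\in\Lambda}v_h\Hil_j,\qquad n_j\coloneqq\dim\Hil_j,\qquad\sum_jn_j=n,
\]
whose summands are permuted by $\rho(\Gamma)$. This action commutes with that of $\Lambda$, so it induces a permutation of the indices $j$. Let $\Gamma_0$ be its kernel. If $n=1$, there is only one index, and $\Gamma_0=\Gamma$.

Choose an orthonormal basis of each $\Hil_j$, and let $w$ be the matrix whose rows $w_1,\dots,w_n$ are these vectors. Then $\tau(v_hw_iw_{i'}^*)=\delta_{h,1}\delta_{i,i'}$. So $ww^*=1$, and $w$ is a unitary of $\M_n$. For $g\in\Gamma_0$, there is a unique $\theta_j(g)\in\Lambda$ with $\Hil_ju_g=v_{\theta_j(g)}\Hil_j$. In the chosen bases, this reads
\[
wu_g=\Big(\bigoplus_jv_{\theta_j(g)}\otimes\pi_j(g)\Big)w
\]
for some unitary matrices $\pi_j(g)$. It follows that $\theta_j$ and $\pi_j$ are morphisms.

The kernel of $\theta_j$ preserves the finite dimensional space $\Hil_j$, whereas $\rho_g\to0$ weakly as $g\to\infty$. So this kernel is finite, hence trivial. Finally, the aspherical $3$-manifold $\theta_j(\Gamma_0)\backslash\HH$ has third homology group $H_3(\Gamma_0;\Z/2)\neq0$. It is therefore compact, and $\theta_j(\Gamma_0)$ has finite index in $\Lambda$.
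\end{proof}

\section{Applications}\label{sec:applications}

Throughout this section, $N_\Gamma=\Gamma\backslash\HH$ and $N_\Lambda=\Lambda\backslash\HH$ are closed hyperbolic $3$-manifolds. By Mostow's theorem \cite{Mostow}, every isomorphism between the fundamental groups of two such manifolds is induced by an isometry, and $\Out(\Lambda)$ is the finite group $\Isom(N_\Lambda)$.

\subsection{Group Factors}

\begin{corollary}\label{cor:factors}
Every integrable embedding $\varphi:L(\Gamma)\to L(\Lambda)$ has the form \eqref{eq:grouplike}. Such an embedding exists if and only if $N_\Gamma$ is a Riemannian cover of $N_\Lambda$, and a surjective one exists if and only if $N_\Gamma$ and $N_\Lambda$ are isometric. An integrable embedding $L(\Gamma)\to M_n(L(\Lambda))$ exists for some $n$ if and only if $N_\Gamma$ and $N_\Lambda$ have a common finite cover.
\end{corollary}

\begin{proof}
The first assertion and the necessity of each condition follow from Theorem \ref{thm:main} and Mostow's theorem, since $\varphi$ is onto only if $\theta$ is. Conversely, an inclusion of groups induces an integrable embedding. If $\Gamma_0$ has index $n$ in $\Gamma$ and embeds in $\Lambda$, then a choice of coset representatives gives an embedding $L(\Gamma)\subseteq M_n(L(\Gamma_0))\subseteq M_n(L(\Lambda))$, under which each $\lambda_g$ has finite support.
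\end{proof}

The description \eqref{eq:grouplike} fails in dimension two.

\begin{example}\label{ex:surface}
Cut a closed orientable hyperbolic surface along a separating simple closed geodesic, and write its fundamental group as $G=G_1*_{\langle c\rangle}G_2$. Let $x=\exp(i(\lambda_c+\lambda_c^*))$. There is an automorphism $\varphi$ of $L(G)$ which is the identity on $L(G_1)$ and conjugation by $x$ on $L(G_2)$. It is integrable, because the coefficients of $x$ decay faster than any exponential.

Suppose that $\varphi$ has the form \eqref{eq:grouplike}. Then $|\widehat w|$ is invariant under $k\mapsto\theta(g)kg^{-1}$ for $g\in G_1$, so the points of its support have finite orbits. For two such points $k$ and $k'$, the element $k^{-1}k'$ commutes with a finite index subgroup of $G_1$, so $k=k'$. Thus $w$ is a multiple of a group element, and so is every $\varphi(\lambda_g)$. This is false for $g\in G_2\setminus\langle c\rangle$, as the elements $c^igc^j$ are distinct.
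\end{example}

\subsection{Lipschitz Morphisms}

Fix a word length $\ell$ on $\Lambda$, and write $\Lip=\Lip_\ell$. Its domain consists of the $a\in C^*_r(\Lambda)$ which preserve the domain of $D_\ell$ and have bounded commutator with it. A $*$-morphism is \emph{Lipschitz} if it maps the domain of one Lipschitz seminorm into the domain of the other \cite{Lat16}. Let $a_k$ be the part of $a$ supported on $\{\ell=k\}$. Applying $[D_\ell,a]$ to the unit vector at the identity gives
\begin{equation}\label{eq:sobolev}
\sum_kk^2\|a_k\|_2^2\leq\Lip(a)^2 .
\end{equation}

\begin{lemma}\label{lem:interpolation}
For all $a\in\dom\Lip$, we have $\|a\|\leq C\|a\|_2^{1/6}(\|a\|_2+\Lip(a))^{5/6}$.
\end{lemma}

\begin{proof}
The estimates of Ozawa and Rieffel \cite[Section 2, Lemma 3.1, Proposition 4.3]{OR} give, for all integers $N\geq1$,
\[
\|a\|\leq CN^{-1/2}\Lip(a)+CN\sum_k\|a_k\|_2 .
\]
Their Lemma 3.1 is stated for finitely supported $a$. Its proof applies here unchanged, since a block of $a$ between two spheres involves only finitely many $a_k$. Normalize so that $\|a\|_2+\Lip(a)=1$, and let $\varepsilon=\|a\|_2$. Split the sum at $k=1/\varepsilon$, and use the Cauchy--Schwarz inequality with \eqref{eq:sobolev}. This gives $\sum_k\|a_k\|_2\leq C\varepsilon^{1/2}$. We conclude by taking $N=\lceil\varepsilon^{-1/3}\rceil$.
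\end{proof}

\begin{theorem}\label{thm:lipschitz}
Let $\varphi:C^*_r(\Gamma)\to C^*_r(\Lambda)$ be a unital $*$-morphism such that $\varphi(\lambda_g)\in\dom\Lip$ for all $g\in\Gamma$, for instance a Lipschitz morphism. Then $\varphi$ has the form \eqref{eq:grouplike} with $w\in C^*_r(\Lambda)$. In particular, if $(C^*_r(\Gamma),\Lip_{\ell'})$ and $(C^*_r(\Lambda),\Lip_\ell)$ are bi-Lipschitz isomorphic for some word lengths $\ell'$ and $\ell$, then $N_\Gamma$ and $N_\Lambda$ are isometric.
\end{theorem}

\begin{proof}
The algebra $C^*_r(\Gamma)$ has a unique tracial state \cite{Harpe}. So $\varphi$ preserves the trace and extends to $L(\Gamma)$. The extension is integrable by \eqref{eq:sobolev}, and Corollary \ref{cor:factors} applies. It remains to prove that $w\in C^*_r(\Lambda)$.

Let $\Sigma$ be a finite symmetric generating set of $\Gamma$ which contains the identity. The nonamenable group $\theta(\Gamma)$ acts on $\Lambda\setminus\{1\}$ by conjugation with cyclic stabilizers. Hence the average over $\Sigma$ of the conjugations by $v_{\theta(s)}$ has norm $\vartheta<1$ on $\ell^2(\Lambda\setminus\{1\})$. For $x\in\dom\Lip$, set
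\[
\Phi(x)\coloneqq\frac1{|\Sigma|}\sum_{s\in\Sigma}\chi(s)\,v_{\theta(s)}\,x\,\varphi(\lambda_s)^*
=\frac1{|\Sigma|}\sum_{s\in\Sigma}v_{\theta(s)}(xw^*)v_{\theta(s)}^*\,w .
\]
The second expression, and the Leibniz inequality applied to the first, give
\begin{equation}\label{eq:averaging}
\|\Phi^m(x)-\tau(xw^*)w\|_2\leq\vartheta^m\|x\|_2,\qquad\Lip(\Phi^m(x))\leq\Lip(x)+mC_\varphi\|x\|,
\end{equation}
where $C_\varphi=\max_{s\in\Sigma}\big(\ell(\theta(s))+\Lip(\varphi(\lambda_s))\big)$. By Lemma \ref{lem:interpolation}, the norms $\|\Phi^{m+1}(x)-\Phi^m(x)\|$ are summable. So $\Phi^m(x)$ converges in norm, and $\tau(xw^*)w\in C^*_r(\Lambda)$. We finish by taking $x=v_h$ with $\widehat w(h)\neq0$.
\end{proof}

\subsection{Isometry Groups}

The group $\ISO(C^*_r(\Lambda),\Lip)$ consists of the $*$-automorphisms which preserve $\Lip$ on self-adjoint elements, where $\Lip=\infty$ off its domain. Bassi, Conti, Farsi and Latr\'emoli\`ere \cite[Section 2.1]{BCFL} proved that this group is compact for pointwise norm convergence, for every quantum compact metric space.

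\begin{theorem}\label{thm:iso}
The group $\ISO(C^*_r(\Lambda),\Lip)$ contains $\Hom(\Lambda,\T)$ and embeds in $\Hom(\Lambda,\T)\rtimes\Isom(N_\Lambda)$, by a morphism which is the identity on $\Hom(\Lambda,\T)$. It is a compact Lie group whose dimension is the first Betti number of $N_\Lambda$.
\end{theorem}

\begin{proof}
Write $\ISO$ for this group. The automorphisms $v_h\mapsto\chi(h)v_h$ are implemented by unitaries which commute with $D_\ell$, so they belong to $\ISO$. The natural morphism $\Hom(\Lambda,\T)\rtimes\Out(\Lambda)\to\Out(L(\Lambda))$ is injective, by the argument on the support of $w$ in Example \ref{ex:surface}. Theorem \ref{thm:lipschitz} therefore gives a morphism $\ISO\to\Hom(\Lambda,\T)\rtimes\Out(\Lambda)$. Its kernel consists of the isometries $\alpha(x)=w^*xw$, with $w$ a unitary of $C^*_r(\Lambda)$. We must show that such a $w$ is a scalar.

For $\beta\in\ISO$, let $\Phi_\beta(x)=|\Sigma|^{-1}\sum_{s\in\Sigma}v_sx\beta(v_s)^*$, where $\Sigma$ now generates $\Lambda$. Taking real and imaginary parts gives $\Lip(\beta(v_s))\leq2\ell(s)$. So \eqref{eq:averaging} holds for all the isometries $\alpha^j$, $j\in\Z$, with the same constants. Hence $\Phi_{\alpha^j}^m(1)$ converges in norm to $\tau(w^{-j})w^j$, uniformly in $j$. For fixed $m$, the map $\beta\mapsto\Phi_\beta^m(1)$ is norm continuous on the compact group $\ISO$. Thus $\{\tau(w^{-j})w^j:j\in\Z\}$ is totally bounded in norm.

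If $\alpha^j$ lies in a small enough neighborhood of the identity, then $w^j$ almost commutes with the $v_s$, and the spectral gap $\vartheta<1$ gives $|\tau(w^j)|\geq\frac12$. By compactness, finitely many translates of the set of these integers $j$ cover $\Z$. So $\{w^j:j\in\Z\}$ is totally bounded in norm. The functions $z\mapsto z^j$ are then equicontinuous on the spectrum of $w$, which must be finite. Since $\Lambda$ is torsion-free and hyperbolic, $C^*_r(\Lambda)$ has no projections other than $0$ and $1$ \cite{Puschnigg}. Hence $w$ is a scalar.

Finally, the compact Lie group $\Hom(\Lambda,\T)$ is closed and has finite index in $\ISO$, so it is open. Its dimension is the first Betti number of $N_\Lambda$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams} S. Adams, \emph{Boundary amenability for word hyperbolic groups and an application to smooth dynamics of simple groups}, Topology \textbf{33} (1994).

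\bibitem{BFS} U. Bader, A. Furman and R. Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. \textbf{194} (2013).

\bibitem{Bargmann} V. Bargmann, \emph{On unitary ray representations of continuous groups}, Ann. of Math. \textbf{59} (1954).

\bibitem{BCFL} J. Bassi, R. Conti, C. Farsi and F. Latr\'emoli\`ere, \emph{Isometry groups of inductive limits of metric spectral triples and Gromov--Hausdorff convergence}, J. Lond. Math. Soc. \textbf{108} (2023).

\bibitem{BM} M. Burger and N. Monod, \emph{Continuous bounded cohomology and applications to rigidity theory}, Geom. Funct. Anal. \textbf{12} (2002).

\bibitem{CIOS} I. Chifan, A. Ioana, D. Osin and B. Sun, \emph{Wreath-like products of groups and their von Neumann algebras I: W*-superrigidity}, Ann. of Math. \textbf{198} (2023).

\bibitem{Connes89} A. Connes, \emph{Compact metric spaces, Fredholm modules, and hyperfiniteness}, Ergodic Theory Dynam. Systems \textbf{9} (1989).

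\bibitem{Connes94} A. Connes, \emph{Noncommutative Geometry}, Academic Press, 1994.

\bibitem{CH} M. Cowling and U. Haagerup, \emph{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. \textbf{96} (1989).

\bibitem{DP} S. Das and J. Peterson, \emph{Poisson boundaries of II$_1$ factors}, Compos. Math. \textbf{158} (2022).

\bibitem{Harpe} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{307} (1988).

\bibitem{Houdayer} C. Houdayer, \emph{Operator algebraic characterization of the noncommutative Poisson boundary}, arXiv:2410.11707.

\bibitem{IPV} A. Ioana, S. Popa and S. Vaes, \emph{A class of superrigid group von Neumann algebras}, Ann. of Math. \textbf{178} (2013).

\bibitem{Lat16} F. Latr\'emoli\`ere, \emph{Equivalence of quantum metrics with a common domain}, J. Math. Anal. Appl. \textbf{443} (2016).

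\bibitem{Mostow} G. D. Mostow, \emph{Strong Rigidity of Locally Symmetric Spaces}, Ann. of Math. Studies 78, Princeton University Press, 1973.

\bibitem{OAI1} OpenAI, \emph{Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint, September 2026, github.com/openai/math.

\bibitem{OAI2} OpenAI, \emph{The arithmetic category and stable recovery of lattice factors}, preprint, September 2026, github.com/openai/math.

\bibitem{Ozawa} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. \textbf{192} (2004).

\bibitem{OR} N. Ozawa and M. A. Rieffel, \emph{Hyperbolic group C*-algebras and free-product C*-algebras as compact quantum metric spaces}, Canad. J. Math. \textbf{57} (2005).

\bibitem{Puschnigg} M. Puschnigg, \emph{The Kadison--Kaplansky conjecture for word-hyperbolic groups}, Invent. Math. \textbf{149} (2002).

\bibitem{Sullivan} D. Sullivan, \emph{Discrete conformal groups and measurable dynamics}, Bull. Amer. Math. Soc. \textbf{6} (1982).

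\bibitem{Zhou} S. Zhou, \emph{ICC property (T) groups without W*-superrigidity}, arXiv:2608.02327.

\end{thebibliography}

\end{document}
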